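\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage{mathptmx}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\susp}{\mathsf{\Sigma}}
\newcommand{\dcat}{\mathsf{D}}
\newcommand{\dbcat}{\mathsf{D}^{\mathsf b}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\lotimes}[1]{\otimes^{\mathbf{L}}_{#1}}
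\newcommand{\RGamma}{\mathbf{R}\Gamma}
\newcommand{\Rpi}{\mathbf{R}\pi_{*}}
\newcommand{\hh}{\operatorname{H}}
\newcommand{\zz}{\operatorname{Z}}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\ca}{ca}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title[Embedding dimension and generation]{The embedding dimension of a commutative ring and \\ generation of its derived category}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is proved that the bounded derived category of any quotient of an $n$-dimensional regular ring $A$ has Rouquier dimension at most $4n$, provided $A$ is essentially of finite type over a field or over the integers, or is a quasi-excellent $\bbQ$-algebra. A bound cubic in $n$ holds whenever $A$ is quasi-excellent, and the bound $4n+2$ holds for all subschemes of projective $n$-space. In particular, the Rouquier dimension of a complete local ring is bounded in terms of its embedding dimension alone. The earlier bounds, obtained from Jacobian ideals and annihilators of cohomology, grow with the defining equations. The main step is to resolve the derived total transform of the ring under an alteration by a sheaf of algebras of global dimension at most $2n+2$.
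\end{abstract}

\maketitle

\section{Introduction}
Let $R$ be a commutative noetherian ring. If $R$ is regular of Krull dimension $d$, every object of the bounded derived category $\dbcat(\fmod R)$ can be assembled from $R$ using shifts, finite sums, summands, and at most $d$ mapping cones. If $R$ is singular one needs a different generator. The least number of cones that suffices, for the best choice of a generator, is the dimension of $\dbcat(\fmod R)$ in the sense of Rouquier~\cite{Rouquier}. It is known to be finite in great generality; see \cite{Rouquier, IT16, Neeman, Aoki, DLT}. How large can it be?

Our first result is that it depends on the equations of $R$ far less than the known estimates suggest.

\begin{theorem}
\label{th:main1}
Let $A$ be a regular ring of Krull dimension $n$ that is either essentially of finite type over a field or an excellent Dedekind domain, or is a quasi-excellent $\bbQ$-algebra. Then, for every ideal $I$ of $A$, one has
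\[
\dim \dbcat(\fmod A/I)\le 4n\,.
\]
\end{theorem}

The established route to upper bounds for singular rings goes through annihilators of cohomology. This is one of the motivations for the work of Iyengar and Takahashi~\cite{IT21}, which finds such annihilators among the powers of the Jacobian ideal. An ideal that annihilates cohomology reduces generation over $R$ to generation over a quotient of $R$, and one then pays for each layer of nilpotents in that quotient. Accordingly, the bounds for singularity categories due to Ballard, Favero, and Katzarkov~\cite{BFK}, Dao and Takahashi~\cite{DT}, Liu~\cite{Liu}, and Mifune~\cite{Mifune24} involve the Loewy length or the multiplicity of the Jacobian ideal, or of a similar ideal. For an artinian ring the standard bound is the Loewy length minus one. We know of no published bound that is independent of $I$, even for artinian quotients of $k[x,y,z]$.

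At the price of a larger bound, the hypotheses on $A$ can be weakened.

\begin{theorem}
\label{th:main2}
Let $A$ be a quasi-excellent regular ring of finite Krull dimension $n$. Then, for every ideal $I$ of $A$, one has
\[
\dim \dbcat(\fmod A/I)\le 2n(n+1)(2n+3)\,.
\]
\end{theorem}

Thus the dimension of the derived category of a complete local ring, and hence that of its singularity category, is bounded by a function of the embedding dimension. The bound is linear when the ring is artinian or contains $\bbQ$; see Corollary~\ref{co:local}. Linear growth is the best one can hope for, even among artinian rings, by Example~\ref{ex:lower}. We do not claim that the constant $4$ is optimal.

Rouquier~\cite{Rouquier} proved that the derived category of a smooth quasi-projective variety of dimension $n$ has dimension at most $2n$. The next result extends this, with a larger constant, to subschemes with arbitrary singularities and nilpotents.

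\begin{theorem}
\label{th:main3}
Let $W$ be either the projective space $\bbP^n$ over a field, or a smooth quasi-projective variety of dimension $n$ over a field of characteristic zero. Then, for every locally closed subscheme $X$ of $W$, one has
\[
\dim\dbcat(\coh X)\le 4n+2\,.
\]
\end{theorem}

To explain the proofs, set $R=A/I$ and take a regular alteration $Y\to\Spec A$ on which $I$ defines a divisor. That divisor does not see the difference between $I$ and its integral closure, so it is too small to recover the $R$-modules; see Example~\ref{ex:derived}. The \emph{derived} total transform $R\lotimes A\mcO_Y$ does recover them. However complicated $I$ may be, its homology lies in degrees $0$ through $n$. The new idea is that, for a suitable $Y$, this homology is governed by a single chain of divisors with regular successive differences, and that the chain yields a sheaf of algebras of global dimension at most $2n+2$. The length of the chain depends on $I$, but it affects only the size of the generator.

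Several ingredients have antecedents. Resolving nilpotents by an endomorphism algebra goes back to Auslander~\cite{Auslander}. Kuznetsov and Lunts~\cite{KL} combined this with blow-ups to construct categorical resolutions, which are glued from a number of pieces that depends on the singularity. The modules attached to a chain of smooth hypersurfaces occur, for plane curves, in the work of Burban, Iyama, Keller, and Reiten~\cite{BIKR}. Descending generation along alterations, and along Gabber's local uniformizations, is the method of Neeman~\cite{Neeman} and Aoki~\cite{Aoki}. Derived base change to a blow-up is used to obtain uniform Brian\c{c}on--Skoda theorems in \cite{MMRS}.

We close the Introduction by returning to annihilators. The cohomology annihilator $\ca(R)$ of \cite{IT16} is defined by a condition on all pairs of finitely generated modules. For rings as in Theorem~\ref{th:main1}, we prove in Corollary~\ref{co:ca} that it lies between $\fa^{4n+1}$ and $\fa$, where $\fa$ is the annihilator of a single Ext-module. The exponent is thus the same for all quotients of $A$.

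\section{Chains of hypersurfaces}
\label{se:chains}
This section contains the local algebra behind the results above. Its goal is Theorem~\ref{th:local}.

Throughout the section $n\ge1$ is an integer and $S$ is a regular local ring of dimension at most $n$. We fix nonzero elements $f_1,\dots,f_m$ of $S$ such that, for each $i$, either $f_i$ is a unit or the ring $S/(f_i)$ is regular. Repetitions are allowed. Set
\[
g_0=1\qquad\text{and}\qquad g_i=f_1\cdots f_i\quad\text{for $1\le i\le m$.}
\]
All $S$-modules in this section are finitely generated.

\subsection*{Chain modules}
A \emph{chain module} is a finite direct sum of modules of the form $S/(g_i)$. The endomorphism ring of $S/(g_i)$ is local or zero, so by the Krull--Remak--Schmidt theorem a direct summand of a chain module is a chain module.

For an $S$-module $H$ annihilated by $g_m$, set
\[
H[i]=(0:_Hg_i)\cong\Hom_S(S/(g_i),H)\qquad\text{and}\qquad \gr_iH=H[i]/H[i-1]\,.
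\]
Then $H[0]=0$ and $H[m]=H$, and $\gr_iH$ is a module over $S/(f_i)$. The module $\gr_i(S/(g_t))$ is zero for $i>t$. For $i\le t$ it is free of rank one over $S/(f_i)$, on the class of $g_t/g_i$.

A complex of modules annihilated by $g_m$ is \emph{strictly exact} if it becomes exact under each functor $(-)[i]$; equivalently, under each $\gr_i$. Since $(-)[i]$ is left exact, such a complex breaks up into strictly exact short sequences. A strictly exact short sequence that ends in a chain module splits.

\begin{lemma}
\label{le:chain}
If $0\to H'\to C_{n-1}\to\cdots\to C_0\to H\to0$ is strictly exact and each $C_k$ is a chain module, then $H'$ is a chain module.
\end{lemma}

\begin{proof}
Set $L=C_{n-1}/H'$. For each $i$, the module $\gr_iL$ is an $(n-1)$st syzygy of $\gr_iH$ over $S/(f_i)$. That ring is zero or regular of dimension at most $n-1$, so $\gr_iL$ is free over it, say of rank $b_i$; we take $b_i=0$ when $f_i$ is a unit. Lifting bases to $L[i]$ gives a map
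\[
\varphi\colon C=\bigoplus_{i=1}^m (S/(g_i))^{b_i}\lra L\,.
\]
By induction on $i$, the sum of the first $i$ blocks of $C$ maps onto $L[i]$.

Let $v$ be one of the standard generators of the $i$th block. Since $f_i\varphi(v)$ is in $L[i-1]$, it equals $\varphi(u_v)$ for some $u_v$ in the sum of the first $i-1$ blocks. The element $f_iv-u_v$ is annihilated by $g_{i-1}$ and by $\varphi$. These elements therefore define a map
\[
\psi\colon C'=\bigoplus_{i=1}^m (S/(g_{i-1}))^{b_i}\lra C\qquad\text{with $\varphi\psi=0$.}
\]
Fix $t$. One has
\[
\gr_tC'=\bigoplus_{i>t}(S/(f_t))^{b_i}\qquad\text{and}\qquad\gr_tC=\bigoplus_{i\ge t}(S/(f_t))^{b_i}\,.
\]
The composition of $\gr_t\psi$ with the projection onto the blocks with $i>t$ is block triangular, with identity maps on the diagonal. Hence $\gr_t\psi$ is injective, and its image is a complement to the $t$th block. That block is mapped isomorphically onto $\gr_tL$ by $\gr_t\varphi$. Thus $0\to C'\to C\to L\to0$ is strictly exact.

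The fiber product of $C\to L$ and $C_{n-1}\to L$ is a strictly exact extension of each of $C$ and $C_{n-1}$. It follows that $H'\oplus C\cong C'\oplus C_{n-1}$, and so $H'$ is a chain module.
\end{proof}

\subsection*{Diagonal complexes}
Complexes are graded homologically, and $\zz_j$ denotes the cycles of degree $j$. Let $K(g)$ be the complex $S\xrightarrow{g}S$ in degrees $1$ and $0$. A complex of $S$-modules is \emph{diagonal} if it is isomorphic to a finite direct sum of shifts of $K(g_0),\dots,K(g_m)$.

\begin{lemma}
\label{le:diagonal}
A bounded complex of free $S$-modules is diagonal if and only if its homology modules are chain modules. A tensor product of two diagonal complexes is diagonal.
\end{lemma}

\begin{proof}
The homology of a diagonal complex clearly consists of chain modules. Conversely, let $N$ be a bounded free complex with this property, and $j$ the least integer with $N_j\ne0$. Since $\hh_j(N)$ has projective dimension at most one, the image of $N_{j+1}\to N_j$ is free. Hence $N$ is the direct sum of a shorter complex and a shift of a two-term free resolution of $\hh_j(N)$. The latter is diagonal, by the uniqueness of minimal resolutions, and an induction finishes the proof of the first claim.

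For the second, if $i\le t$ then $g_i$ divides $g_t$, so $K(g_i)\otimes_SK(g_t)\cong K(g_i)\otimes_SK(0)$. This is $K(g_i)\oplus\susp K(g_i)$.
\end{proof}

\subsection*{Truncated DG modules}
Let $B$ be a DG $S$-algebra with $B_0=S$ and $B_j=0$ for $j<0$, and suppose that $B$ is diagonal as a complex of $S$-modules. Then $g_m$ is a boundary in $B$, so it annihilates the homology of every DG $B$-module.

Let $\mcA$ be the category of DG $B$-modules $N$ with finitely generated components such that
\begin{equation}
\label{eq:truncated}
N_j=0\quad\text{for $j<0$ and for $j>n+1$,}\qquad\text{and}\qquad \zz_{n+1}(N)=0\,.
\end{equation}
Its morphisms are the $B$-linear chain maps of degree zero; we do not pass to homotopy classes. This category is closed under finite sums and DG submodules.

For a DG $B$-module $N$, write $N^{\tau}$ for its quotient by the DG submodule $\zz_{n+1}(N)\oplus N_{>n+1}$. Set
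\[
P_{j,i}=(B\otimes_S\susp^jK(g_i))^{\tau}\qquad\text{and}\qquad P=\bigoplus_{j=0}^n\bigoplus_{i=0}^mP_{j,i}\,.
\]
These are objects of $\mcA$. They are diagonal as complexes, by Lemma~\ref{le:diagonal} and because the truncation leaves $\susp^tK(g_i)$ unchanged for $t\le n$ and kills it for $t>n$. For $N$ in $\mcA$ there is a natural isomorphism
\begin{equation}
\label{eq:represent}
\Hom_{\mcA}(P_{j,i},N)\cong\{(z,w)\in\zz_j(N)\times N_{j+1}\mid \partial w=g_iz\}\,.
\end{equation}
We call a morphism $\varphi$ in $\mcA$ \emph{admissible} if $\Hom_{\mcA}(P,\varphi)$ is surjective. Each object receives an admissible morphism from an object in $\add P$, the category of summands of finite sums of copies of $P$.

\begin{lemma}
\label{le:admissible}
A morphism $\varphi\colon U\to N$ in $\mcA$ is admissible if and only if, for all $i$ and $j$, it induces surjections
\[
\textup{(a)}\ \ U_j\to N_j\,,\qquad \textup{(b)}\ \ \zz_j(U)\to\zz_j(N)\,,\qquad \textup{(c)}\ \ \hh_j(U)[i]\to\hh_j(N)[i]\,.
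\]
In this case, with $N'$ the kernel of $\varphi$, each sequence $0\to\hh_j(N')\to\hh_j(U)\to\hh_j(N)\to0$ is strictly exact.
\end{lemma}

\begin{proof}
Suppose $\varphi$ is admissible. A cycle $z$ represents a class in $\hh_j(N)[i]$ precisely when it is part of a pair $(z,w)$ as in \eqref{eq:represent}. This gives (c). For $i=m$ every cycle is part of such a pair, which gives (b), and hence (a) for $j=0$. For $j\ge1$ one has $\Hom_{\mcA}(P_{j-1,0},N)\cong N_j$, which gives (a).

Conversely, assume (a)--(c), and let $(z,w)$ be a pair as in \eqref{eq:represent}. By (c) there is such a pair $(z',w')$ for $U$ with $\varphi(z')=z+\partial u$ for some $u$. Lift $u$ to $u'$ using (a), and replace the pair by $(z'-\partial u',w'-g_iu')$. Now $\varphi(z')=z$, so $w-\varphi(w')$ is a cycle. By (b) it can be made zero by adding a cycle to $w'$.

The last assertion follows from the homology exact sequence and (c).
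\end{proof}

\begin{theorem}
\label{th:local}
For each $N$ in $\mcA$ there is an exact sequence
\[
0\lra U^{(2n)}\lra\cdots\lra U^{(0)}\lra N\lra0
\]
with each $U^{(k)}$ in $\add P$, which remains exact under $\Hom_{\mcA}(P,-)$. Consequently, the ring $\End_{\mcA}(P)$ has global dimension at most $2n+2$.
\end{theorem}

\begin{proof}
Starting from $N^{(0)}=N$, for $0\le k<n$ choose an admissible morphism $U^{(k)}\to N^{(k)}$ with $U^{(k)}$ in $\add P$, and let $N^{(k+1)}$ be its kernel. Each component of $N^{(n)}$ is an $n$th syzygy over $S$, and so is free. By Lemmas~\ref{le:admissible} and \ref{le:chain}, the homology modules of $N^{(n)}$ are chain modules. Thus $N^{(n)}$ is diagonal. We continue the resolution by means of the following statement.

\smallskip
\emph{Let $0\le j\le n$, and let $L$ in $\mcA$ be diagonal with $L_t=0$ for $t<j$. There is an admissible morphism $U\to L$, with $U$ in $\add P$, whose kernel is diagonal and is zero in degrees $\le j$.}
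\smallskip

Indeed, the summands of $L$ that begin in degree $j$ give a basis $z_1,\dots,z_b$ of $L_j$ and elements $w_1,\dots,w_b$ with $\partial w_a=g_{i_a}z_a$, such that $L_{j+1}=\zz_{j+1}(L)\oplus\bigoplus_aSw_a$. By \eqref{eq:represent} they define a morphism $U'=\bigoplus_aP_{j,i_a}\to L$. It is bijective in degree $j$ and surjective on the boundaries of degree $j$, so it is bijective on $\hh_j$. Choose a finite sum $U''$ of modules $P_{t,i}$ with $t>j$, and a morphism $U''\to L$ that is surjective under $\Hom_{\mcA}(P_{t,i},-)$ for all $t>j$ and all $i$. Set $U=U'\oplus U''$.

We check the conditions of Lemma~\ref{le:admissible} for $U\to L$. In degree $j$ they are provided by $U'$. As in the proof of that lemma, $U''$ provides (b) and (c) in degrees $>j$, and (a) in degrees $>j+1$. Condition (a) in degree $j+1$ follows from (b) and the decomposition of $L_{j+1}$. So $U\to L$ is admissible. Its kernel is zero in degrees $\le j$ and has free components. The strictly exact sequences of homology modules end in chain modules, so they split. Hence the kernel is diagonal, by Lemma~\ref{le:diagonal}. This proves the statement.

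Apply it for $j=0,\dots,n$ in turn, beginning with $N^{(n)}$, to get $U^{(n)},\dots,U^{(2n)}$. The last kernel is concentrated in degree $n+1$, so it is zero by \eqref{eq:truncated}.

Set $\Lambda=\End_{\mcA}(P)$, a module-finite $S$-algebra. The functor $\Hom_{\mcA}(P,-)$ identifies $\add P$ with the category of finitely generated projective right $\Lambda$-modules. By what has been proved, $\Hom_{\mcA}(P,N)$ has projective dimension at most $2n$ for each $N$ in $\mcA$. Any finitely generated right $\Lambda$-module has a presentation induced by a morphism in $\add P$. The kernel $N$ of that morphism is in $\mcA$, and $\Hom_{\mcA}(P,N)$ is a second syzygy of the given module.
\end{proof}

\section{Sheaves of algebras}
\label{se:sheaves}
In this section we pass from local global dimension to Rouquier dimension. What matters for the applications is that the cost of doing so is additive; see Theorem~\ref{th:global}.

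For an object $G$ of a triangulated category, $\langle G\rangle_1$ consists of the summands of finite sums of shifts of $G$. The class $\langle G\rangle_{l+1}$ consists of the summands of extensions of an object in $\langle G\rangle_1$ by one in $\langle G\rangle_l$. The \emph{dimension} of the category is the least $l$ such that it equals $\langle G\rangle_{l+1}$ for some $G$. We use freely that an extension of objects in $\langle G\rangle_l$ and $\langle G\rangle_{l'}$ lies in $\langle G\rangle_{l+l'}$, and that an exact functor $\Phi$ takes $\langle G\rangle_l$ into $\langle\Phi G\rangle_l$.

Let $Y$ be a projective scheme over a noetherian ring, with very ample line bundle $\mcO(1)$. Let $e\ge0$ be an integer such that $\hh^i(Y,-)$ vanishes on quasi-coherent sheaves for $i>e$. Let $\Lambda$ be a coherent sheaf of $\mcO_Y$-algebras, and write $\coh\Lambda$ for the category of coherent right $\Lambda$-modules.

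\subsection*{Regularity}
A coherent sheaf $\mcF$ is \emph{$t$-regular} if $\hh^i(Y,\mcF(t-i))=0$ for all $i>0$. In this case $\mcF$ is $(t+1)$-regular, $\mcF(t)$ is globally generated, and for $u\ge0$ the sections of $\mcF(t+u)$ are sums of products of sections of $\mcF(t)$ and of $\mcO(u)$; see \cite[\S8]{Quillen}. Fix an integer $\rho\ge1$ such that $\Lambda$ is $\rho$-regular.

\begin{lemma}
\label{le:regular}
Let $\mcF$ in $\coh\Lambda$ be $t$-regular, and let $\Lambda(-t)^b\to\mcF$ be a morphism that is surjective under $\hh^0(Y,-(t))$. Then it is surjective, and its kernel is $(t+\rho)$-regular.
\end{lemma}

\begin{proof}
The morphism is surjective because $\mcF(t)$ is globally generated; let $\mcF'$ be its kernel. It is also surjective on sections after twisting by $t+\rho-1$, so $\hh^1(Y,\mcF'(t+\rho-1))$ embeds in $\hh^1(Y,\Lambda(\rho-1))^b=0$. For $i\ge2$, the group $\hh^i(Y,\mcF'(t+\rho-i))$ sits between $\hh^{i-1}(Y,\mcF(t+\rho-i))$ and $\hh^i(Y,\Lambda(\rho-i))^b$, and both are zero.
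\end{proof}

\subsection*{Ghosts}
A morphism in a derived category is a \emph{ghost} if it is zero in homology. The next lemma is standard; compare \cite{Christensen, Olander}.

\begin{lemma}
\label{le:ghost}
If each stalk of $\Lambda$ has global dimension at most $g$, then any composition of $g+e+1$ ghosts in $\dbcat(\coh\Lambda)$ is zero.
\end{lemma}

\begin{proof}
A coherent $\Lambda$-module has a resolution of length at most $g$ by locally projective ones. For $\mcF$ coherent and locally projective, and $\mcG$ quasi-coherent, one has $\Ext^i_{\Lambda}(\mcF,\mcG)\cong\hh^i(Y,\mathcal{H}om_{\Lambda}(\mcF,\mcG))$. Hence, by Baer's criterion, quasi-coherent $\Lambda$-modules have injective dimension at most $g+e$. We may work in their bounded derived category, which contains $\dbcat(\coh\Lambda)$ as a full subcategory.

Given a complex $C$, choose a morphism from $C$ to a sum of shifts of injectives that is injective in homology, and let $C'\to C$ be its fiber. Every ghost into $C$ factors through $C'$, and the homology of $C'$ is, up to a shift, a cosyzygy of that of $C$. By iteration, a composition of $g+e$ ghosts into $C$ factors through a complex with injective homology. Any ghost into such a complex is zero.
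\end{proof}

\subsection*{Generation}
The result below is a variant of Rouquier's bound for smooth varieties; it needs no ground field.

\begin{theorem}
\label{th:global}
Suppose each stalk of $\Lambda$ has global dimension at most $g$. Then
\[
\dbcat(\coh\Lambda)=\langle G\rangle_{g+2e+1}\qquad\text{for}\quad G=\bigoplus_{k=0}^{g+2e}\Lambda(-k\rho)\,.
\]
To build an object of $\coh\Lambda$ in this number of steps, only the shifts $\susp^iG$ with $-e\le i\le g+e$ are needed.
\end{theorem}

\begin{proof}
Let $C$ be a bounded complex of coherent $\Lambda$-modules. Choose $u\ge1$ such that all the sheaves $C_j(u)$ and $\zz_j(C)(u)$ are $0$-regular. The Koszul complex on a set of sections generating $\mcO(u)$ is a locally split exact sequence $0\to\mcO_Y\to K^0\to K^1\to\cdots$, in which $K^s$ is a sum of copies of $\mcO((s+1)u)$. Let $K$ be the complex $K^0\to\cdots\to K^e$. The cone of $\mcO_Y\to K$ is isomorphic to $\susp^{-e}\mcF$ for a vector bundle $\mcF$, and $\Ext^{e+1}(\mcF,\mcO_Y)=0$. So $\mcO_Y$ is a summand of $K$ in the derived category. Hence $C$ is a summand of $\Tot T$, where $T$ is the complex of complexes
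\[
T^0\lra\cdots\lra T^e\qquad\text{with $T^s=K^s\otimes C$.}
\]
It suffices to prove that $\Tot T$ is in $\langle G\rangle_{g+2e+1}$.

Call a complex $T^0\to\cdots\to T^e$ of bounded complexes \emph{$t$-regular} if all the sheaves $T^s_j$ and $\zz_j(T^s)$ are $t$-regular. The one above is $0$-regular. Call a complex \emph{$t$-free} if it is a finite sum of shifts of $\Lambda(-t)$ and of the cone of the identity of $\Lambda(-t)$.

Suppose $T$ is $t$-regular. For each $s$, generators of the modules of sections of $\zz_j(T^s)(t)$ and of $T^s_j(t)$ define a morphism $U^s\to T^s$ from a $t$-free complex. Set $Q^s=U^s\oplus U^{s-1}$ for $0\le s\le e$, where $U^{-1}=0$, with differential $Q^s\to Q^{s+1}$ given by $(x,y)\mapsto(0,x)$. The maps $U^s\to T^s$ extend to a morphism $Q\to T$. By Lemma~\ref{le:regular}, it is surjective on components and on cycles, and its kernel $T'$ is $(t+\rho)$-regular. In particular, each sequence
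\[
0\lra\hh_j(T'^s)\lra\hh_j(Q^s)\lra\hh_j(T^s)\lra0
\]
is exact.

Set $l=g+2e+1$. Applying this construction $l$ times gives an exact sequence
\[
0\lra Q_l\lra Q_{l-1}\lra\cdots\lra Q_0\lra T\lra0
\]
that stays exact under each $\hh_j$, and in which $Q_k^s$ is $k\rho$-free for $k<l$. Totalize over $k$ and $s$ to get a bounded complex of complexes $V$, with $V^r=\bigoplus_{s-k=r}Q_k^s$. It has the following properties.
\begin{enumerate}[{\quad\rm(1)}]
\item $\Tot V$ is quasi-isomorphic to $\Tot T$.
\item $V^r=0$ for $r>e$, and $V^r$ is in $\langle G\rangle_1$ for $r\ge-g-e$.
\item For each $j$, the complex $\hh_j(V^{\bullet})$ is exact in degrees $r<0$, for it is quasi-isomorphic to $\hh_j(T^{\bullet})$.
\end{enumerate}
Consider the quotients $W_r=\Tot(V^{\le r})$ of $\Tot V$ and the exact triangles
\[
\susp^{-r}V^r\lra W_r\lra W_{r-1}\lra\,.
\]
For $r\le0$, property (3) implies that the second page of the spectral sequence of $V^{\le r}$ is concentrated in column $r$. The first map in the triangle is therefore surjective in homology, so the second is a ghost. By Lemma~\ref{le:ghost}, the map $W_0\to W_{-g-e-1}$ is zero, and hence so is the map $\Tot V\to W_{-g-e-1}$. Thus $\Tot V$ is a summand of $\Tot(V^{\ge-g-e})$. By (2), the latter is in $\langle G\rangle_{g+2e+1}$.

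When $C$ is a module, one can take each $U^s$ to be a module. Then each $V^r$ is a module in $\add G$ for $r\ge-g-e$, and the last assertion follows.
\end{proof}

\section{Subschemes of a regular scheme}
\label{se:subschemes}
We now combine the two preceding sections. The main result is Theorem~\ref{th:bound}, from which we deduce Theorems~\ref{th:main1} and \ref{th:main3}.

Let $W$ be a regular integral scheme of dimension $n\ge1$ that is projective over a noetherian ring. This includes the affine case, for $\Spec A$ is projective over $A$. Let $X$ be a closed subscheme of $W$ with $\varnothing\ne X\ne W$.

\subsection*{DG resolutions}
There is a sheaf $E$ of DG $\mcO_W$-algebras, and a quasi-isomorphism of DG algebras $E\to\mcO_X$, such that $E_0=\mcO_W$, each $E_j$ is a vector bundle, and $E_j=0$ unless $0\le j\le n$. The construction is the usual one; see \cite[\S2]{Avramov} for the affine case. Every coherent sheaf on $W$ is a quotient of a vector bundle, so one can kill the cycles degree by degree by freely adjoining vector bundles. This gives a resolution $E'$, and one sets $E=E'/(E'_{>n}+\partial E'_{n+1})$. The component $E_n$ is an $n$th syzygy, so it is locally free. We do not need $E$ to be commutative.

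Write $\dcat(E)$ for the derived category of quasi-coherent DG $E$-modules. Restriction along the quasi-isomorphism $E\to\mcO_X$ identifies the derived category of quasi-coherent $\mcO_X$-modules with $\dcat(E)$. Under this identification, $\dbcat(\coh X)$ consists of the objects with bounded coherent homology.

\begin{lemma}
\label{le:lift}
For each $M$ in $\dbcat(\coh X)$ there is a bounded complex $F$ of DG $E$-modules $F^p$ such that $\Tot F\cong M$ in $\dcat(E)$, each $F^p_j$ is a vector bundle on $W$, and $F^p_j=0$ unless $0\le j\le n$. If $M$ is a sheaf, then $F$ can be taken to be a single DG module.
\end{lemma}

\begin{proof}
Represent $M$ by a complex $M^a\to\cdots\to M^b$ of coherent sheaves. Let $\Theta$ be the ring whose modules are the complexes of abelian groups indexed by $a,\dots,b$; it is free of finite rank over $\bbZ$. View $M$ as a DG module, concentrated in degree zero, over the DG algebra $\Theta\otimes_{\bbZ}E$. By killing cycles one gets a resolution $F'\to M$ over this DG algebra, in nonnegative degrees, whose components are vector bundles. Set $F=F'/(F'_{>n}+\partial F'_{n+1})$. The action of $\Theta$ makes $F$ a complex $F^a\to\cdots\to F^b$ of DG $E$-modules, and $F^p\to M^p$ is a locally free resolution of length at most $n$.
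\end{proof}

\subsection*{The derived total transform}
Regard the differential $\partial$ as an endomorphism of the vector bundle $\bigoplus_jE_j$, and let $r$ be its generic rank. Let $J_s\subseteq\mcO_W$ be its ideal of $s\times s$ minors, and set
\[
J=J_1J_2\cdots J_r\ne0\,.
\]
We call a dominant, generically finite morphism of finite type $\pi\colon Y\to W$ \emph{monomializing} if $Y$ is regular and integral, with an ample line bundle, and $J\mcO_Y$ defines a Cartier divisor whose prime components are regular. By the dimension inequality, $\dim Y\le n$.

Fix such a morphism and set $B=\pi^*E$. This sheaf of DG algebras is the derived total transform of $X$.

\begin{lemma}
\label{le:divisors}
There are divisors $0=D_0<D_1<\cdots<D_m$ on $Y$ such that each $D_i-D_{i-1}$ is a regular prime divisor and, for each $y\in Y$, the complex $B_y$ is diagonal with respect to local equations $g_0,\dots,g_m$ of these divisors.
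\end{lemma}

\begin{proof}
The product of the ideals $J_s\mcO_Y$ is invertible, so each of them is. Set $S=\mcO_{Y,y}$. Since $J_1S$ is principal, it is generated by an entry $d_1$ of a matrix of $\partial$ over $S$. Row and column operations turn that matrix into the block sum of $(d_1)$ and a matrix whose entries are multiples of $d_1$. The ideal of $(s-1)$-minors of the latter is $d_1^{-1}J_sS$, which is again principal. Continuing in this way, one finds that the matrix of $\partial$ is equivalent to a diagonal one with nonzero entries
\[
d_1\mid d_2\mid\cdots\mid d_r\,,\qquad\text{where $J_sS=(d_1\cdots d_s)$.}
\]
Thus the $d_s$ are local equations of an increasing sequence of effective divisors on $Y$, namely the successive differences of the divisors defined by the $J_s\mcO_Y$. Their prime components are regular. Refine this sequence, adding one prime component at a time, to get $D_0,\dots,D_m$.

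Since $X\ne W$ and $\pi$ is dominant, the complex $B_y$ is generically exact. Hence its total homology is the torsion submodule of the cokernel of $\partial$, which is $\bigoplus_sS/(d_s)$. This is a chain module, and so are its summands $\hh_j(B_y)$. Now apply Lemma~\ref{le:diagonal}.
\end{proof}

Let $\mcA$ now denote the category of DG $B$-modules with coherent components that satisfy \eqref{eq:truncated}. With $K_i$ the complex $\mcO(-D_i)\to\mcO_Y$ in degrees $1$ and $0$, set
\[
P=\bigoplus_{j=0}^n\bigoplus_{i=0}^m(B\otimes\susp^jK_i)^{\tau}\,.
\]
For $N$ in $\mcA$, let $h(N)$ be the sheaf of $B$-linear chain maps $P\to N$ of degree zero, and set $\Lambda=h(P)$. Then $\Lambda$ is a coherent $\mcO_Y$-algebra and $h(N)$ is a coherent right $\Lambda$-module. On stalks, these are the constructions of Section~\ref{se:chains}. Theorem~\ref{th:local} thus shows that each stalk of $\Lambda$ has global dimension at most $2n+2$.

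It follows that every object of $\dbcat(\coh\Lambda)$ has a bounded resolution by locally projective modules. As $\Lambda$ acts on $P$ by endomorphisms of DG $B$-modules, one gets an exact functor
\[
\Psi=-\lotimes{\Lambda}P\colon\dbcat(\coh\Lambda)\lra\dcat(B)\,.
\]
Its values have bounded coherent homology, and $\Psi(\Lambda)\cong P$.

\begin{lemma}
\label{le:dense}
Let $F$ be as in Lemma~\ref{le:lift}. Then $\pi^*F$ is a bounded complex in $\mcA$, and $\Psi(h(\pi^*F))\cong\pi^*\Tot F$.
\end{lemma}

\begin{proof}
The first assertion is clear. For $N$ in $\mcA$, consider the resolution of a stalk $N_y$ provided by Theorem~\ref{th:local}. Applying $h$ to it gives a projective resolution of $h(N)_y$, and applying $-\otimes_{\Lambda_y}P_y$ to the result gives back the original resolution. Hence the evaluation map $h(N)\otimes_{\Lambda}P\to N$ is bijective, and $\Tor_i^{\Lambda_y}(h(N)_y,P_y)=0$ for $i>0$. So $\Psi(h(\pi^*F))$ can be computed termwise, and it is $\Tot\pi^*F$.
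\end{proof}

\begin{theorem}
\label{th:bound}
Suppose there is a projective monomializing morphism $\pi\colon Y\to W$ for which $\mcO_W\to\Rpi\mcO_Y$ has a left inverse in the derived category. If $\hh^i(Y,-)$ vanishes on quasi-coherent sheaves for $i>e$, then
\[
\dbcat(\coh X)=\langle G\rangle_{2n+2e+3}\qquad\text{for some $G$ in $\dbcat(\coh X)$.}
\]
There is a finite set of shifts of $G$ that suffices to build every coherent sheaf on $X$ in this number of steps.
\end{theorem}

\begin{proof}
The relative \v{C}ech complex of a finite affine cover of $Y$ defines an exact functor $\Rpi\colon\dcat(B)\to\dcat(E)$. Since $\pi$ is proper, one gets an exact functor
\[
\Phi=\Rpi\circ\Psi\colon\dbcat(\coh\Lambda)\lra\dbcat(\coh X)\,.
\]
Given $M$ in $\dbcat(\coh X)$, choose $F$ as in Lemma~\ref{le:lift}. Lemma~\ref{le:dense} and the projection formula yield
\[
\Phi(h(\pi^*F))\cong\Tot F\otimes_{\mcO_W}\Rpi\mcO_Y\qquad\text{in $\dcat(E)$.}
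\]
As $\Tot F$ is a bounded complex of vector bundles, tensoring with it is an exact functor from the derived category of $W$ to $\dcat(E)$. The hypothesis on $\pi$ therefore implies that $M\cong\Tot F$ is a summand of $\Phi(h(\pi^*F))$. When $M$ is a sheaf, $h(\pi^*F)$ is in $\coh\Lambda$. It remains to apply Theorem~\ref{th:global} with $g=2n+2$, and to take for $G$ the image under $\Phi$ of the generator found there.
\end{proof}

\subsection*{Alterations}
A projective monomializing morphism exists in each of the following cases.
\begin{enumerate}[{\quad\rm(1)}]
\item $W$ is essentially of finite type over a field or an excellent Dedekind domain. Blow up $J$, and then take a regular projective alteration on which the preimage of the exceptional divisor has strict normal crossings. Such an alteration exists for schemes of finite type by de Jong~\cite[Theorem~4.1]{deJong} over a field, and by \cite[Theorem~1.2.5]{Temkin17} in general; the construction localizes.
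\item $W$ is a quasi-excellent $\bbQ$-scheme. Here $\pi$ can be taken birational, by principalization of ideals; see Hironaka~\cite{Hironaka} and Temkin~\cite[\S1.1]{Temkin18}.
\end{enumerate}
For the splitting we use Bhatt's derived direct summand theorem \cite[Theorem~1.2]{Bhatt}: if $A$ is a regular ring and $Y\to\Spec A$ is proper and surjective, then $A\to\RGamma(Y,\mcO_Y)$ has a left inverse in $\dcat(A)$.

\begin{proof}[Proof of Theorem~\ref{th:main1}]
A regular ring is a finite product of domains, so one may assume that $A$ is a domain. The case $I=A$ is trivial. If $I=0$, then $\dbcat(\fmod A)=\langle A\rangle_{n+1}$, by Theorem~\ref{th:global} with $e=0$. Otherwise $n\ge1$; take $W=\Spec A$ and $X=\Spec A/I$, and choose $\pi$ as in (1) or (2). Since $Y$ is integral of dimension at most $n$ and $\pi$ is generically finite, the fibers of $\pi$ have dimension at most $n-1$. One may thus take $e=n-1$. By Bhatt's theorem, Theorem~\ref{th:bound} applies, and it yields $\dbcat(\fmod A/I)=\langle G\rangle_{4n+1}$.
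\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main3}]
Restriction to an open subscheme is essentially surjective on bounded derived categories. By passing to a smooth compactification of $W$ and to the closure of $X$, one may assume that $W$ is projective and $X$ is closed and nonempty. If $X=W$, Theorem~\ref{th:global} gives the bound $3n$. Otherwise we apply Theorem~\ref{th:bound} with $e=n$, and only the splitting needs to be checked.

In characteristic zero take $\pi$ birational; then $\Rpi\mcO_Y\cong\mcO_W$. For $W=\bbP^n_k$, the total space $Y'$ of $\pi^*\mcO(-1)$ is proper and surjective over $\Spec A$, where $A=k[x_0,\dots,x_n]$. So $A\to\RGamma(Y',\mcO_{Y'})$ has a left inverse. This is a morphism of complexes of graded $A$-modules with bounded finitely generated homology, so the component of degree zero of a left inverse is again one. Sheafifying it on $\bbP^n_k$ gives the required splitting.
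\end{proof}

\section{Quasi-excellent rings}
\label{se:excellent}
For a general quasi-excellent ring we use local uniformization in place of a regular alteration. The costs of the various steps then multiply instead of adding.

We need two results from the literature. The first is due to Gabber; see \cite[Expos\'e~VII, Th\'eor\`eme~1.1, and Expos\'e~II, Th\'eor\`eme~3.2.1]{ILO}. Let $W'$ be an integral quasi-excellent noetherian scheme and $Z$ a proper closed subset. There are finitely many dominant, generically finite morphisms of finite type $Y_{\alpha}\to W'$, with $Y_{\alpha}$ regular and integral, under which the preimage of $Z$ is the support of a strict normal crossings divisor. Moreover, there is a proper, surjective, generically finite morphism $Y\to W'$, with $Y$ integral, that factors Zariski locally on $Y$ through the $Y_{\alpha}$.

For the second, let $R$ be a noetherian ring and $G$ an object of $\dbcat(\fmod R)$. Define classes $\langle G\rangle^{\oplus}_l$ in $\dbcat(\Mod R)$ in the same way as $\langle G\rangle_l$, except that arbitrary sums of copies of finitely many shifts of $G$ are allowed in the first step. Then
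\begin{equation}
\label{eq:compact}
\langle G\rangle^{\oplus}_l\cap\dbcat(\fmod R)=\langle G\rangle_l\,,
\end{equation}
because the objects of $\dbcat(\fmod R)$ are compact in $\dbcat(\Mod R)$; see \cite[\S2.2]{BvdB} and \cite[\S\S3, 6]{Rouquier}.

\begin{proof}[Proof of Theorem~\ref{th:main2}]
As before, one may assume that $A$ is a domain and $0\ne I\ne A$. Set $R=A/I$, and let $E$ and $J$ be as in Section~\ref{se:subschemes} for $W=\Spec A$. Apply Gabber's theorem to the blow-up of $J$ and its exceptional divisor. After refining, we may assume that each $Y_{\alpha}=\Spec A_{\alpha}$ is affine; it is monomializing over $W$. By Chow's lemma, we may assume that $Y$ is projective over $A$. As in the proof of Theorem~\ref{th:main1}, $\hh^i(Y,-)=0$ for $i\ge n$.

Choose a finite cover of $Y$ by nonvanishing loci of sections of positive powers of $\mcO(1)$, each of which maps over $A$ to some $Y_{\alpha}$. Below, $V$ ranges over the intersections of members of this cover. Each $V$ is affine, is again such a nonvanishing locus, and comes with a homomorphism $A_{\alpha}\to\mcO(V)$ for some $\alpha$. Let $\Lambda_{\alpha}$ and $P_{\alpha}$ be the algebra and the DG module attached to $Y_{\alpha}$ in Section~\ref{se:subschemes}, and set
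\[
P_V=P_{\alpha}\otimes_{A_{\alpha}}\mcO(V)\,.
\]
We first build $\dbcat(\fmod R)$ from the $P_V$, and then build the $P_V$ from one object of $\dbcat(\fmod R)$.

Let $M$ be in $\dbcat(\fmod R)$ and $F$ as in Lemma~\ref{le:lift}. Since $\dbcat(\fmod\Lambda_{\alpha})=\langle\Lambda_{\alpha}\rangle_{2n+3}$, Lemma~\ref{le:dense} shows that $\Tot F\otimes_AA_{\alpha}$ is in $\langle P_{\alpha}\rangle_{2n+3}$. Both of these are bounded complexes of projective $A_{\alpha}$-modules. Derived base change to $\mcO(V)$ therefore gives
\begin{equation}
\label{eq:onV}
\Tot F\otimes_A\mcO(V)\in\langle P_V\rangle_{2n+3}\qquad\text{in $\dcat(E)$.}
\end{equation}
Let $C$ be the \v{C}ech complex of $\mcO_Y$ for the chosen cover. By Bhatt's theorem, $A\to C$ has a left inverse $C\to A$ in $\dcat(A)$. Its restriction to the subcomplex $C^{>n}$ is zero, because $A$ has injective dimension $n$. So $A$ is a summand of $C^{\le n}$, and hence $M$ is a summand of $\Tot F\otimes_AC^{\le n}$. The complex $C^{\le n}$ has $n+1$ terms, each a finite sum of rings $\mcO(V)$. From \eqref{eq:onV} one gets
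\begin{equation}
\label{eq:fromPV}
M\in\Big\langle\bigoplus_VP_V\Big\rangle_{(n+1)(2n+3)}\,.
\end{equation}

Next we claim that there is a finite set $\Delta$ of integers with the following property: for every $t\ge0$, the sheaf $\mcO(t)$ is a summand, in the derived category of $Y$, of a complex in degrees $0,\dots,n-1$ whose terms are finite sums of sheaves $\mcO(u)$ with $u\in\Delta$. Indeed, $\mcO(t)$ is $0$-regular for all but finitely many $t\ge0$, and the exceptions can be put in $\Delta$. When it is $0$-regular, Lemma~\ref{le:regular}, with $\Lambda=\mcO_Y$, gives an exact sequence
\[
0\lra\mcF\lra\mcO(-(n-1)\rho)^{b_{n-1}}\lra\cdots\lra\mcO(-\rho)^{b_1}\lra\mcO_Y^{b_0}\lra\mcO(t)\lra0\,.
\]
Since $\Ext^n(\mcO(t),\mcF)=0$, the claim follows.

Extend $P_V$ to a bounded DG $(E\otimes_A\mcO_Y)$-module $\mcP_V$ on $Y$ with coherent components. For example, take the DG submodule of the direct image of $P_V$ generated by a large enough coherent graded subsheaf. Set
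\[
G=\bigoplus_V\bigoplus_{u\in\Delta}\RGamma(Y,\mcP_V(u))\,.
\]
This is an object of $\dbcat(\fmod R)$. By the claim, any direct sum of complexes $\RGamma(Y,\mcP_V(t))$ with $t\ge0$ lies in $\langle G\rangle^{\oplus}_n$. Now $P_V$ is the colimit of a sequence of such complexes, under multiplication by the section that defines $V$. It is therefore the cone of a morphism between two such sums, and so lies in $\langle G\rangle^{\oplus}_{2n}$. Combining this with \eqref{eq:fromPV} and \eqref{eq:compact} gives $M\in\langle G\rangle_{2n(n+1)(2n+3)}$.
\end{proof}

\begin{corollary}
\label{co:local}
Let $R$ be a noetherian local ring of embedding dimension $n$. If $R$ is complete, then $\dim\dbcat(\fmod R)\le2n(n+1)(2n+3)$. If $R$ is artinian, or is complete and contains $\bbQ$, or is essentially of finite type over a field or over $\bbZ$, then $\dim\dbcat(\fmod R)\le4n$. The same bounds hold for the singularity category of $R$.
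\end{corollary}

\begin{proof}
In each case $R=A/I$ for a regular local ring $(A,\fm)$ to which the relevant theorem applies. For complete rings this is Cohen's structure theorem, which also shows that an artinian local ring is finite over a field or a complete discrete valuation ring. If $I$ contains an element $x\notin\fm^2$, one may replace $A$ by $A/(x)$. So one can arrange that $\dim A=n$. The last assertion holds because the singularity category is a quotient of $\dbcat(\fmod R)$.
\end{proof}

\section{Annihilators of cohomology}
\label{se:annihilators}
Here we record what the uniform bound says about annihilators. For a commutative noetherian ring $R$, let $\ca^v(R)$ be the ideal of elements that annihilate $\Ext^v_R(M,N)$ for all finitely generated $R$-modules $M$ and $N$. These ideals increase with $v$, and their stable value is the cohomology annihilator $\ca(R)$; see \cite{IT16}. We write $\Omega L$ for a first syzygy of a module $L$.

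\begin{corollary}
\label{co:ca}
Let $A$ be as in Theorem~\ref{th:main1} and set $R=A/I$. There is a finitely generated $R$-module $L$ such that
\[
\fa^{4n+1}\subseteq\ca(R)\subseteq\fa\qquad\text{for}\quad\fa=\ann_R\Ext^1_R(L,\Omega L)\,.
\]
\end{corollary}

\begin{proof}
One may assume that $A$ is a domain and $0\ne I\ne A$. By the last part of Theorem~\ref{th:bound}, there is an object $G'$ of $\dbcat(\fmod R)$ from which every finitely generated $R$-module can be built in $4n+1$ steps without using shifts. Choose a resolution $Q$ of $G'$ by finitely generated free modules and set $L_u=\Coker(Q_{u+1}\to Q_u)$. For $u\gg0$ one has $\Omega L_u=L_{u+1}$, and $\Ext^{u+1}_R(G',N)\cong\Ext^1_R(L_u,N)$ for every $R$-module $N$.

Let $\fa_u$ be the annihilator of $\Ext^1_R(L_u,L_{u+1})$. Multiplication on $L_u$ by an element of $\fa_u$ factors through a free module, so $\fa_u$ annihilates $\Ext^{u+1}_R(G',N)$ for every $N$. The long exact sequences of Ext then give $\fa_u^{4n+1}\subseteq\ca^{u+1}(R)\subseteq\ca(R)$.

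Choose $v\ge1$ with $\ca(R)=\ca^v(R)$. For $u\gg0$ one has $\Ext^1_R(L_u,-)\cong\Ext^v_R(L_{u-v+1},-)$, and hence $\ca(R)\subseteq\fa_u$. Take $L=L_u$ for such a $u$.
\end{proof}

\section{Examples}
\label{se:examples}
The first example shows that the order of growth in Theorem~\ref{th:main1} is correct, and that the embedding dimension cannot be replaced by the Krull dimension of the quotient.

\begin{example}
\label{ex:lower}
Let $k$ be a field and $R=k[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$. This is an artinian complete intersection of codimension $n$, so $\dim\dbcat(\fmod R)\ge n-1$ by a result of Bergh, Iyengar, Krause, and Oppermann~\cite{BIKO}. Together with Corollary~\ref{co:local}, this shows that the largest dimension of the derived category of an artinian local ring of embedding dimension $n$ lies between $n-1$ and $4n$.

For rings of positive Krull dimension there is also the lower bound $\dim\dbcat(\fmod R)\ge\dim R$, proved for all commutative noetherian rings by Mifune~\cite{Mifune26}.
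\end{example}

The next one compares the new bound with those that come from nilpotence.

\begin{example}
Let $k$ be a field and $R=k[x,y,z]/I$, where $I$ is primary to $\fm=(x,y,z)$ and is contained in $\fm^t$. The Loewy length of $R$ is at least $t$, and the Jacobian ideal of $R$ lies in $\fm^{3t-3}R$. So the Loewy length of the quotient of $R$ by its Jacobian ideal also tends to infinity with $t$. Theorem~\ref{th:main1} gives $\dim\dbcat(\fmod R)\le12$ for every $t$ and every $I$.
\end{example}

The last one shows what is lost if the derived total transform is replaced by the ordinary one.

\begin{example}
\label{ex:derived}
Let $A=k[x,y]$ and $I=(x^2,y^2)$, and set $R=A/I$. Let $Y$ be the blow-up of the origin and $D$ the divisor defined by $I\mcO_Y$. Since $xy$ is a section of $I\mcO_Y$, it annihilates the cohomology of every complex of sheaves on $D$. It does not annihilate $R$, so $R$ is not a summand of the direct image of any such complex. On the other hand, $\RGamma(Y,R\lotimes A\mcO_Y)\cong R$. The element $xy$ is thus accounted for by the higher homology of the derived total transform.
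\end{example}

\end{document}
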